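\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\eu}{eu}
\def\IH{\mathit{IH}}
\def\IC{\mathit{IC}}
\def\vir{\mathrm{vir}}
\def\bC{\mathbb C}
\def\bQ{\mathbb Q}
\def\bZ{\mathbb Z}
\def\bH{\mathbb H}
\def\fP{\mathfrak P}
\def\fX{\mathfrak X}
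\def\la{\lambda}
\def\de{\delta}
\def\eps{\varepsilon}
\def\wC{\widetilde C}
\def\wg{\tilde g}
\def\oM{\overline M}

\begin{document}
\title[Semistable sheaves on curves with double points]{Semistable sheaves on curves with double points and representations of symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the intersection cohomology of the moduli spaces of semistable sheaves, of every rank and degree, on an integral curve with nodes, cusps or arbitrary double points. The local type of a sheaf is a dominant weight of a product of symplectic groups. The intersection cohomology of the closure of the stable sheaves of a given type is the multiplicity space of the corresponding representation in the intersection cohomology of the moduli space of bundles on a smooth curve of the same genus. In particular this decides which types of stable sheaves exist. The proof reduces the problem to chains of lattices, which are then counted by Gelfand--Tsetlin patterns.
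\end{abstract}
\maketitle

\section{Introduction}

Semistable sheaves on a rational curve with one node can be listed. Mozgovoy \cite{Mo} obtained the list from the description of indecomposable sheaves by Drozd and Greuel \cite{DG}; degree zero had been treated by Burban and Kreu{\ss}ler \cite{BK}. It shows that stable sheaves exist only for coprime rank and degree, and that exactly one of them is then not locally free. In arithmetic genus at least two the classification is wild \cite{DG}, but two questions remain. Which local structures can a stable sheaf have at the singular points? What is the topology of the corresponding moduli spaces?

For smooth curves the cohomology was computed in \cite{HN,AB,Za} in the coprime case, and the intersection cohomology in general by Mozgovoy and Reineke \cite{MR} and Meinhardt \cite{Me}. For singular curves much is known in rank one, see for example \cite{Be,MY,MS}. In higher rank the computations known to us concern rank two on nodal curves: irreducible curves in \cite{BDK,DK,Das,Wu} and reducible ones in \cite{BDS,HLY}.

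In this paper we treat all ranks, degrees and genera, and all double points. Let $C$ be an integral projective complex curve of arithmetic genus $g\ge1$ whose singular points have multiplicity two, that is, are of type $A_n$. Let $\pi:\wC\to C$ be the normalization and $\wg$ its genus. Then $g=\wg+\sum_p\de_p$, where $\de_p$ is the delta invariant of the singular point $p$. Put
$$G=\prod_p\Sp(2\de_p)\subset\Sp(2g).$$
The rings between the completed local ring at $p$ and its normalization form a chain $R_{\de_p}\subset\dots\subset R_1\subset R_0$. The completed stalk of a torsion-free sheaf $F$ of rank $r$ is isomorphic to $R_{i_1}\oplus\dots\oplus R_{i_r}$. The numbers
\begin{equation}\label{type}
\la_{p,c}=\#\{a\mid i_a\le\de_p-c\},\qquad 1\le c\le\de_p,
\end{equation}
form a dominant weight $\la$ of $G$, which we call the \emph{type} of $F$. Vector bundles have type $0$, and at a node $\la_{p,1}$ is the number of non-free summands. We write $V_\la$ for the irreducible representation of highest weight $\la$, and $(\la,\la)=\sum\la_{p,c}^2$.

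Let $M_C(r,d)$ be the moduli space of semistable sheaves of rank $r$ and degree $d=\chi(F)-r(1-g)$. Let $M_\la$ be the locus of stable sheaves of type $\la$, and $\oM_\la$ its closure.

For a smooth curve $X$ of genus $g$, the intersection cohomology of the closure of the stable locus in $M_X(r,d)$ is built from $H^1(X)$ by a rule independent of $X$. Namely, there is a graded representation $\bH^*=\bH^*_g(r,d)$ of $\Sp(2g)$ which yields these Hodge structures when $H^1(X)$ is substituted for the standard representation. Its character is given by the explicit formulas \eqref{ar}, \eqref{zagier}, \eqref{Omega} and \eqref{H}. For coprime $r$ and $d$ it is $H^*(M_X(r,d))$ with the usual symplectic action. Our main result is

\begin{theorem}\label{main}
For all $r\ge1$, $d\in\bZ$ and every dominant weight $\la$ of $G$,
$$\IH^k(\oM_\la)\simeq\Hom_G\bigl(V_\la,\ \bH^{k+(\la,\la)}\bigr).$$
This is an isomorphism of Hodge structures if the $\Sp(2\wg)$-module on the right is evaluated on $H^1(\wC)$. In particular:
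\begin{enumerate}
\item A stable sheaf of rank $r$, degree $d$ and type $\la$ exists if and only if $V_\la$ occurs in $\bH^*$.
\item If $g\ge2$, then $\IH^*(M_C(r,d))\simeq(\bH^*)^G$.
\end{enumerate}
\end{theorem}

For $g=1$ this recovers the count of stable sheaves quoted above. At the other extreme, let $C$ be rational with a single point of type $A_{2g}$. Then $G=\Sp(2g)$, so every multiplicity space in the cohomology of the moduli space on a smooth curve is realized as the intersection cohomology of one projective variety.

In the coprime case we also determine the Hodge--Deligne polynomials of all $M_\la$ (Corollary \ref{strata}). For the Euler number $\eu$ the answer is a single trace.

\begin{theorem}\label{euler}
Let $C$ be rational and $\gcd(r,d)=1$. Let $\gamma=(\gamma_p)\in G$, where $\gamma_p$ has characteristic polynomial
$$1-u+u^2-\dots+u^{2\de}\ \text{ for type }A_{2\de-1},\qquad
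1+u^2+u^4+\dots+u^{2\de}\ \text{ for type }A_{2\de}.$$
Then $\eu(M_C(r,d))=\sum_k(-1)^k\tr(\gamma\mid\bH^k)$.
\end{theorem}

For $r=1$ this is Beauville's formula \cite{Be} for the multiplicity of $C$ in the count of rational curves on a K3 surface. Traces of this kind were studied as Casson invariants of fibred knots in \cite{BN}.

In Section \ref{sec:sheaves} we introduce chains. These are bundles on $\wC$ with a sequence of lattices at each singular point, and they form smooth stacks mapping to the stack of sheaves on $C$. At a node they are the generalized parabolic bundles of Bhosle \cite{Bh}, with a subspace of arbitrary dimension.

In Section \ref{sec:local} we solve the local problem. We bound the dimension of the variety of chains over a given sheaf, and show that the components attaining the bound are indexed by symplectic Gelfand--Tsetlin patterns. A single step of a chain is a Hecke modification for the symmetric space $\GL_{2r}/(\GL_r\times\GL_r)$ or a twisted form of it. The appearance of symplectic groups is therefore in line with Nadler's Satake equivalence \cite{Na}, although we do not use it.

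In Section \ref{sec:chains} we count semistable chains. Summed over all weights, they satisfy the Harder--Narasimhan recursion of a smooth curve of genus $g$, with the same initial terms. When $r$ and $d$ are not coprime we also use the cohomological integrality theorem of \cite{Me,BDIKP}.

In Section \ref{sec:moduli} we combine the two computations. The estimate along the strictly semistable locus is modelled on the virtual smallness argument of \cite{MeR,MR}.

\section{Sheaves and chains}\label{sec:sheaves}

Let $O=\bC[[x]]$. The completed local ring at a double point with invariant $\de$ is $R_\de$, where
$$S=O\oplus O\tau,\qquad R_i=O+x^iS=O\oplus Ox^i\tau.$$
Here $\tau^2=x$ for type $A_{2\de}$, and $\tau^2=\tau$ for type $A_{2\de-1}$.

A \emph{lattice} of rank $r$ is a finitely generated $O$-submodule $F$ of a free $S[x^{-1}]$-module of rank $r$ such that $F[x^{-1}]$ is the whole module. Morphisms of lattices are $S[x^{-1}]$-linear. A lattice is a torsion-free $R_i$-module for large $i$, so by a theorem of Bass \cite{Ba} it is a direct sum of ideals. If $\tau^2=\tau$, the two branches of $S$ occur equally often and pair up to copies of $S$. Hence
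$$F\simeq R_{i_1}\oplus\dots\oplus R_{i_r},\qquad i_1\ge\dots\ge i_r\ge0.$$
We call $i=(i_1,\dots,i_r)$ the \emph{position} of $F$. It is determined by $SF/F\simeq\bigoplus O/x^{i_a}$. The lattice is an $R_\de$-module if and only if $i_1\le\de$, and then its type $\la$ is defined by \eqref{type}.

One checks directly that
\begin{equation}\label{hom}
\Hom(R_j,R_l)=O\,x^{\max(l-j,0)}\oplus O\,x^l\tau\subset S.
\end{equation}
It follows that the codimension of $\End F$ in $\End(SF)$ is
\begin{equation}\label{N}
N(i):=\sum_{a,b}\max(i_a,i_b).
\end{equation}
If $i_1\le\de$, then $N(i)=\de r^2-(\la,\la)$.

\begin{lemma}\label{dimM}
The set $M_\la$ is constructible. It is either empty or irreducible of dimension $D-(\la,\la)$, where $D=(g-1)r^2+1$.
\end{lemma}

\begin{proof}
Send a sheaf $F$ of type $\la$ to the bundle $E=\pi^*F/\text{torsion}$ together with the lattices $F_p\subset SF_p=E_p$. Here the subscript $p$ denotes the completed stalk on $C$. This identifies the groupoid of such sheaves with the points of a fibre bundle over a component of $\Bun_r(\wC)$, with fibre $\prod_p\Aut(E_p)/\Aut(F_p)$. This stack is smooth and irreducible. By \eqref{N} its dimension is $(\wg-1)r^2+\sum_p\de_pr^2-(\la,\la)$. Stability is an open condition, and the automorphisms of a stable sheaf are scalars.
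\end{proof}

\begin{definition}
A \emph{chain} $A$ of rank $r$ is a vector bundle $E$ of rank $r$ on $\wC$ together with, for each singular point $p$, lattices
$$E_p=F_{p,0}\supset F_{p,1}\supset\dots\supset F_{p,\de_p},\qquad xF_{p,s-1}\subset F_{p,s}.$$
Its \emph{weight} $m$ has the coordinates $m_{p,s}=\dim(F_{p,s-1}/F_{p,s})-r$. We regard $m$ as a weight of $G$.
\end{definition}

The last lattice contains $x^{\de_p}E_p$, so it is an $R_{\de_p}$-module. These lattices define a torsion-free subsheaf $F(A)\subset\pi_*E$. The degree of $A$ is by definition that of $F(A)$.

Let $\fP(r,d,m)$ be the stack of chains of rank $r$, degree $d$ and weight $m$. Each $F_{p,s-1}/xF_{p,s-1}$ has dimension $2r$. So $\fP(r,d,m)$ is a tower of bundles with fibres $\Gr(r+m_{p,s},2r)$ over a component of $\Bun_r(\wC)$. For $|m_{p,s}|\le r$ it is smooth and irreducible, and
\begin{equation}\label{dimP}
\dim\fP(r,d,m)=(g-1)r^2-(m,m).
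\end{equation}

A chain over a given sheaf $F$ is a collection of flags in the spaces $x^{-\de_p}F_p/F_p$, subject to closed conditions. Thus $A\mapsto F(A)$ is a projective morphism of stacks. We denote its fibre by $Y_m(F)=\prod_pY_{m_p}(F_p)$.

Over the stack in the proof of Lemma \ref{dimM}, these fibres form the bundle associated with a torsor under the unit group of the finite-dimensional algebra
\begin{equation}\label{group}
\prod_p\End(F_p)/x^{2\de_p}\End(SF_p).
\end{equation}
Such a group is connected, and its torsors over schemes are Zariski locally trivial.

A saturated subsheaf $F'\subset F(A)$ determines a subchain $A'$, by intersecting $E$ and all lattices with the span of $F'$. Taking images gives a quotient chain $A''$ with $F(A'')=F(A)/F'$. We say that $A$ is an extension of $A''$ by $A'$. Rank, degree and weight are additive in extensions.

\begin{lemma}\label{ext}
The stack of extensions of $A''$ by $A'$, with $A'$ and $A''$ varying, is a tower of affine bundles over a vector bundle stack over $\fP(r',d',m')\times\fP(r'',d'',m'')$. Its relative dimension is
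$$\langle A',A''\rangle=r'd''-r''d'+(g-1)r'r''-(m',m'').$$
\end{lemma}

\begin{proof}
The extensions of $E''$ by $E'$ form a vector bundle stack of rank
$$r'\chi(E'')-r''\chi(E')+(\wg-1)r'r''.$$
Given $F_{p,s-1}$, the next lattice is a subspace of $F_{p,s-1}/xF_{p,s-1}$ with prescribed intersection with $F'_{p,s-1}/xF'_{p,s-1}$ and prescribed image in the quotient. Such subspaces form an affine space of dimension $(r'+m'_{p,s})(r''-m''_{p,s})$. Add these numbers and use $\chi(E)=d+(1-g)r+\sum(r+m_{p,s})$.
\end{proof}

\section{Chains of lattices and patterns}\label{sec:local}

In this section we fix one singular point and drop the index $p$. For a lattice $F$ of type $\la$ and $m\in\bZ^\de$, the variety $Y_m(F)$ consists of the sequences $F_0\supset\dots\supset F_\de=F$ of weight $m$ in which $xF_{s-1}\subset F_s$ and $F_0$ has position $0$.

\begin{theorem}\label{local}
We have $2\dim Y_m(F)\le(\la,\la)-(m,m)$. The number of irreducible components attaining this bound is the dimension of the weight space $V_\la(m)$ of the $\Sp(2\de)$-module $V_\la$.
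\end{theorem}

We first study a single \emph{step}, that is, a pair of lattices $F\subset F'$ with $xF'\subset F$. For fixed $F$, steps correspond to arbitrary subspaces $U=xF'/xF$ of $W=F/xF$. We put $k=\dim U=\dim F'/F$.

For $F=R_j$ the space $W$ has the basis $e=1$, $f=x^j\tau$. We call the steps given by
\begin{equation}\label{order}
U=\langle e\rangle,\quad W,\quad 0,\quad\langle f\rangle
\end{equation}
\emph{elementary}. Put $\eps=1$ if $e\in U$ and $\phi=1$ if $f\in U$, and let them be $0$ otherwise. Then $k=\eps+\phi$, and $F'$ has position $\max(j+\eps-\phi,0)$.

Now let $F=\bigoplus R_{i_a}$, so that $W=\bigoplus W_a$ with $W_a=\langle e_a,f_a\rangle$. By \eqref{hom}, the image of $\Hom(R_{i_a},R_{i_b})$ in $\Hom(W_a,W_b)$ is as follows.
\begin{itemize}
\item[(a)] If $i_a>i_b$, it consists of all maps killing $f_a$.
\item[(b)] If $i_a<i_b$, it consists of all maps with image in $\langle f_b\rangle$.
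\item[(c)] If $i_a=i_b$, it is spanned by the identity and the map $e_a\mapsto f_b$, $f_a\mapsto0$. There is one exception: if $i_a=i_b=0$ and $\tau^2=\tau$, the second map is $e_a\mapsto f_b$, $f_a\mapsto f_b$.
\end{itemize}
The group $\Aut F$ acts on $W$ through the unit group of the image of $\End F$, which is connected.

\begin{lemma}\label{steps}
Every step is isomorphic to a direct sum of elementary steps, possibly after replacing $\tau$ by $1-\tau$ if $\tau^2=\tau$. In particular $\Aut F$ has finitely many orbits of subspaces $U\subset W$. For a fixed $\tau$, the multiplicities of the elementary steps are determined by the orbit.
\end{lemma}

\begin{proof}
Let $n_j$ be the number of $a$ with $i_a=j$. For $j>0$ let $W^e_j$ and $W^f_j$ be the spans of the corresponding $e_a$ and $f_a$, and put $W^0=\bigoplus_{i_a=0}W_a$. Filter $W$ so that the successive quotients, from bottom to top, are
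$$\dots,\ W^f_2,\ W^f_1,\ W^0,\ W^e_1,\ W^e_2,\ \dots$$
By (a)--(c), the image of $\End F$ preserves this filtration and contains all endomorphisms that strictly lower it. It acts on the quotients through $M_{n_0}(S/xS)\times\prod_{j>0}M_{n_j}(\bC)$, where $M_{n_j}(\bC)$ acts on $W^e_j$ and $W^f_j$ simultaneously.

The unipotent group of the filtration moves any subspace to its associated graded subspace. So the orbits are classified by a pair of subspaces of $\bC^{n_j}$ for each $j>0$, and a subspace of $W^0$, up to the action of the units of these matrix algebras. Two subspaces of $\bC^{n_j}$ are spanned by subsets of a common basis. This gives elementary summands, whose multiplicities are determined by the dimensions of the two subspaces and of their intersection.

If $\tau^2=x$, the same argument applies to $W^0$, filtered by $\tau W^0$. If $\tau^2=\tau$, then $W^0=\tau W^0\oplus(1-\tau)W^0$. A subspace is the direct sum of its intersections $U_1,U_2$ with the two summands and the graph of an isomorphism between subspaces of them. Choose $\tau$ so that $\dim U_1\ge\dim U_2$. We get $\dim U_2$ summands with $U=W$ and $\dim U_1-\dim U_2$ summands with $U=\langle f\rangle$. The graph gives summands with $U=\langle e\rangle$, and the remaining ones have $U=0$.
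\end{proof}

For a sequence $v$ we write $|v|$ for the sum of its entries. Partitions are written with $r$ entries, zeros allowed.

\begin{lemma}\label{pieri}
Let $F\subset F'$ be a step, with positions $i$ and $i'$. Then the $\Aut F$-orbit of $U$ has dimension
$$\tfrac12\bigl(N(i')-N(i)+k(2r-k)-\Delta\bigr)\quad\text{with }\Delta\ge0.$$
For fixed $F$, the orbits with $\Delta=0$ are in bijection with the pairs of partitions $(\kappa,i')$ such that $\kappa-i$ and $\kappa-i'$ lie in $\{0,1\}^r$. For these orbits $k=2|\kappa|-|i|-|i'|$.
\end{lemma}

\begin{proof}
Write $U=\bigoplus U_a$ as in Lemma \ref{steps}. Order the summands so that $i_1\ge\dots\ge i_r$, and so that for equal $i_a$ the $U_a$ appear in the order \eqref{order}. Put
$$k_a=\eps_a+\phi_a,\qquad \ell_a=i_a+\eps_a-\phi_a,\qquad \ell_a^+=\max(\ell_a,0).$$
Then $i'$ is the decreasing rearrangement of $(\ell_a^+)$.

The dimension of the orbit is that of the image of $\End F$ in $\Hom(U,W/U)$. It equals $\sum_{a,b}d(a,b)$, where $d(a,b)$ is the dimension of the image of $\Hom(R_{i_a},R_{i_b})$ in $\Hom(U_a,W_b/U_b)$. We claim that
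\begin{equation}\label{dab}
d(a,b)+d(b,a)=2\eps_a+k_b-k_ak_b\qquad\text{for }a\le b.
\end{equation}
If $i_a>i_b$, then (a) and (b) give $d(a,b)=\eps_a(2-k_b)$ and $d(b,a)=k_b(1-\phi_a)$, and the claim follows. If $i_a=i_b$, then both cases of (c) give
$$d(a,b)=\eps_a(1-\phi_b)+\begin{cases}0&\text{if }U_a\subset U_b,\\1&\text{otherwise.}\end{cases}$$
So $d(a,b)+d(b,a)$ takes the following values, which agree with \eqref{dab}:
$$\begin{array}{c|cccc}
U_a\backslash U_b&\langle e\rangle&W&0&\langle f\rangle\\\hline
\langle e\rangle&2&2&2&2\\
W&&0&2&1\\
0&&&0&1\\
\langle f\rangle&&&&0
\end{array}$$

Since $k(2r-k)=\sum_{a,b}(k_a+k_b-k_ak_b)$, formulas \eqref{N} and \eqref{dab} give
$$\Delta=\sum_{a,b}\bigl(\max(\ell_a^+,\ell_b^+)-\ell_{\min(a,b)}\bigr).$$
Every term is non-negative, and $\Delta=0$ if and only if $\ell_1\ge\dots\ge\ell_r\ge0$.

In that case there is no summand with $i_a=0$ and $U_a=\langle f\rangle$, so the choice of $\tau$ plays no role. We have $i'=\ell$, and $\kappa=i+\eps$ is a partition because of our ordering. Conversely, given $(\kappa,i')$, put $\eps=\kappa-i$ and $\phi=\kappa-i'$. Among indices with equal $i_a$, both $\eps_a$ and $\eps_a-\phi_a$ are non-increasing. This is exactly the order \eqref{order}. By Lemma \ref{steps}, different pairs give different orbits. Finally, $k=|\eps|+|\phi|$.
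\end{proof}

A \emph{pattern} with top row $\la$ consists of integer sequences $\la^{(s)}$ and $\mu^{(s)}$ of length $s$, for $1\le s\le\de$, such that $\la^{(\de)}=\la$ and
\begin{gather*}
\la^{(s)}_1\ge\mu^{(s)}_1\ge\la^{(s)}_2\ge\dots\ge\la^{(s)}_s\ge\mu^{(s)}_s\ge0,\\
\mu^{(s)}_1\ge\la^{(s-1)}_1\ge\mu^{(s)}_2\ge\dots\ge\la^{(s-1)}_{s-1}\ge\mu^{(s)}_s.
\end{gather*}
Its weight is given by $m_s=|\la^{(s)}|+|\la^{(s-1)}|-2|\mu^{(s)}|$. By Zhelobenko's branching rule \cite{Zh}, the number of patterns with top row $\la$ and weight $m$ is $\dim V_\la(m)$. The usual sign of the weight is the opposite one, but $V_\la(m)\simeq V_\la(-m)$.

\begin{proof}[Proof of Theorem \ref{local}]
Divide $Y_m(F)$ into finitely many pieces according to the isomorphism classes of the steps $F_s\subset F_{s-1}$. A non-empty piece maps equivariantly onto an orbit of $\Aut F$, and the fibre is a piece of the same kind for $F_{\de-1}$. By induction it is irreducible, and its dimension is the sum of the dimensions of $\de$ orbits.

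Let $i^{(s)}$ be the position of $F_s$, so that $i^{(0)}=0$ and $i^{(\de)}=i$. By Lemma \ref{pieri}, twice the dimension of the piece is
$$\sum_s\bigl(N(i^{(s-1)})-N(i^{(s)})+r^2-m_s^2-\Delta_s\bigr)=(\la,\la)-(m,m)-\sum_s\Delta_s.$$
This proves the bound. The pieces attaining it correspond to the sequences of partitions
$$0=i^{(0)},\ \kappa^{(1)},\ i^{(1)},\ \dots,\ \kappa^{(\de)},\ i^{(\de)}=i$$
in which $\kappa^{(s)}-i^{(s-1)}$ and $\kappa^{(s)}-i^{(s)}$ lie in $\{0,1\}^r$ and
$$r+m_s=2|\kappa^{(s)}|-|i^{(s)}|-|i^{(s-1)}|.$$

All entries of $\kappa^{(s)}$ and $i^{(s)}$ are at most $s$. For $1\le c\le s$ put
$$\la^{(s)}_c=\#\{a\mid i^{(s)}_a\le s-c\},\qquad \mu^{(s)}_c=\#\{a\mid\kappa^{(s)}_a\le s-c\}.$$
The condition $\kappa^{(s)}-i^{(s)}\in\{0,1\}^r$ is equivalent to the first line of inequalities in the definition of a pattern. The condition $\kappa^{(s)}-i^{(s-1)}\in\{0,1\}^r$ is equivalent to the second. All entries of a pattern with top row $\la$ lie between $0$ and $\la_1\le r$, so every such pattern comes from a unique sequence. Finally, $|\la^{(s)}|=rs-|i^{(s)}|$ and $|\mu^{(s)}|=rs-|\kappa^{(s)}|$. Hence the weight of the pattern is $m$.
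\end{proof}

For example, at a node with $\la=(b)$, the variety $Y_m(F)$ is the disjoint union of the $\Gr(j,b)\times\Gr(l,b)$ with $j+l=b+m$. Only the component with $j=l$ attains the bound. It exists exactly when $m$ is a weight of the $b$-th symmetric power of $\bC^2$.

\section{Semistable chains}\label{sec:chains}

Let $K$ be the Grothendieck ring of graded polarizable mixed Hodge structures. We adjoin a square root $y$ of $q=[\bQ(-1)]$, and complete so that series with weights tending to $-\infty$ converge. This is a $\la$-ring, in which $y$ and the variables $z$, $t$ below are line elements. We write $\Exp$ for the plethystic exponential.

For a stack $\fX$, let $[\fX]\in K$ be the class of its cohomology with compact support. For a smooth stack $\fX$ and an irreducible projective variety $Z$ put
$$[\fX]_\vir=(-y)^{-\dim\fX}[\fX],\qquad
[\IH(Z)]_\vir=(-y)^{-\dim Z}\sum_k(-1)^k[\IH^k(Z)].$$

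Let $z_1,\dots,z_g$ be the coordinates on the maximal torus of $\Sp(2g)$, and put
\begin{equation}\label{ar}
a_r=(-y)^{(1-g)r^2}\,
\frac{\prod_{j=1}^g\prod_{c=1}^r(1-y^{2c-1}z_j)(1-y^{2c-1}z_j^{-1})}{(q^r-1)\prod_{c=1}^{r-1}(q^c-1)^2}.
\end{equation}
Define $a_{r,d}$ as the unique solution of the Harder--Narasimhan recursion
\begin{equation}\label{HN}
a_r=\sum q^{\sum_{j<l}(r_jd_l-r_ld_j)}\,a_{r_1,d_1}\cdots a_{r_n,d_n}.
\end{equation}
The sum is over all decompositions $(r,d)=\sum(r_j,d_j)$ with $d_1/r_1>\dots>d_n/r_n$. By Zagier \cite{Za},
\begin{equation}\label{zagier}
a_{r,d}=\sum_{r_1+\dots+r_n=r}a_{r_1}\cdots a_{r_n}\prod_{j=1}^{n-1}\frac{q^{(r_j+r_{j+1})\{(r_1+\dots+r_j)d/r\}}}{1-q^{r_j+r_{j+1}}},
\end{equation}
where $\{\ \}$ is the fractional part. Define $\Omega_{r,d}$ by
\begin{equation}\label{Omega}
1+\sum a_{r,d}\,t^r=\Exp\Bigl(\frac{\sum\Omega_{r,d}\,t^r}{y^{-1}-y}\Bigr),
\end{equation}
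with both sums taken over a fixed slope $d/r$.

All these are series in $y^{-1}$ whose coefficients are virtual characters of $\Sp(2g)$. Restrict such a character to the product of $\Sp(2\wg)$ and the maximal torus of $G$, and substitute $y^{-1}[H^1(\wC)]$ for the standard representation of $\Sp(2\wg)$. This defines a homomorphism of $\la$-rings $\ev$ with values in $K[z_{p,s}^{\pm1}]$.

Let $\fP^{ss}(r,d,m)\subset\fP(r,d,m)$ be the open substack where $F(A)$ is semistable.

\begin{proposition}\label{count}
We have $\sum_m[\fP^{ss}(r,d,m)]_\vir\,z^m=\ev(a_{r,d})$.
\end{proposition}

\begin{proof}
The class of any component of $\Bun_r(\wC)$ is
$$\frac{\prod_{c=0}^{r-1}\Lambda(q^c)}{(q^r-1)\prod_{c=1}^{r-1}(q^c-1)^2},\qquad
\Lambda(u)=\sum_k(-u)^k[\wedge^kH^1(\wC)],$$
see \cite{AB,BD}. Each step of a chain contributes a Grassmannian. The finite form of the Jacobi triple product identity gives
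$$\sum_{m=-r}^r[\Gr(r+m,2r)]_\vir\,z^m=(-y)^{-r^2}\prod_{c=1}^r(1-y^{2c-1}z)(1-y^{2c-1}z^{-1}).$$
This is the factor of \eqref{ar} that belongs to one variable $z_j$. There are $g-\wg$ steps, so
$$\sum_m[\fP(r,d,m)]_\vir\,z^m=\ev(a_r).$$

Stratify the stacks by the Harder--Narasimhan filtration of $F(A)$. It induces a filtration of $A$ by subchains, and the classes of the strata are given by Lemma \ref{ext}. By \eqref{dimP}, in an extension of $A''$ by $A'$ we have
\begin{equation}\label{dimadd}
\dim\fP=\dim\fP'+\dim\fP''+2\bigl((g-1)r'r''-(m',m'')\bigr).
\end{equation}
So, in terms of virtual classes, an extension contributes only the factor $q^{r'd''-r''d'}$, which does not depend on the weights. The left hand sides in the proposition therefore satisfy the image of the recursion \eqref{HN} under $\ev$.
\end{proof}

To pass from stacks to varieties, put
$$\theta(A)=\sum_p\sum_{s=0}^{\de_p-1}\dim(F_{p,s}/F_{p,\de_p}).$$
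This is a linear function of the rank and the weight of $A$.

\begin{definition}
A chain $A$ is \emph{semistable} if $F(A)$ is semistable and $\theta(A')/r'\le\theta(A)/r$ for every non-zero subchain $A'$ with $d'/r'=d/r$.
\end{definition}

\begin{lemma}\label{git}
\begin{enumerate}
\item If $F(A)$ is semistable, then $A$ has a unique filtration whose quotients are semistable chains of slope $d/r$ with strictly decreasing values of $\theta/r$.
\item The semistable chains with fixed $d/r$ and $\theta/r$ form an abelian category of finite length, closed under extensions.
\item The semistable chains form an open substack $\fP^\theta(r,d,m)\subset\fP^{ss}(r,d,m)$. It is a quotient stack and has a good moduli space $P(r,d,m)$, with a projective morphism $\nu:P(r,d,m)\to M_C(r,d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The semistable sheaves of a fixed slope form an abelian category, on which $F\mapsto x^{-\de_p}F_p/F_p$ is exact. A chain over $F$ gives subspaces of these spaces. The number $\theta(A')$ is the sum of the dimensions of their intersections with the corresponding spaces for $F(A')$. Hence $\theta$ is supermodular on subsheaves of the same slope, and the usual proof of the Harder--Narasimhan theorem gives (1).

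For (2), take a morphism $A\to B$ and let $I$ be the image of $F(A)\to F(B)$. Over $I$ there are a quotient chain $A''$ of $A$ and a subchain $B'$ of $B$, and the lattices of $A''$ are contained in those of $B'$. Semistability gives $\theta(A'')\ge\theta(B')$, so $A''=B'$. It follows that the kernel, image and cokernel are semistable with the same $\theta/r$. Closure under extensions follows from the same comparison.

For (3), write the stack of semistable sheaves as $[Q/\GL_n]$, where $Q\to M_C(r,d)$ is a good quotient \cite{Si}. The pull-back of $\fP^{ss}$ to $Q$ is a closed subscheme of a bundle of products of Grassmannians. Take the product of the Pl\"ucker line bundles. Twist a power of it by a power of the determinant of the fibre of $F$ at a smooth point, so that the scalars act trivially. Now form the GIT quotient relative to $M_C(r,d)$; it is projective over $M_C(r,d)$. The one-parameter subgroups that have a limit in $Q$ correspond to filtrations of $F$ by subsheaves of the same slope. So the Hilbert--Mumford criterion, computed as for collections of subspaces of a vector space, is our definition of semistability.
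\end{proof}

We use the following form of the cohomological integrality theorem. Part (1) is due to Meinhardt \cite[Theorem 1.1]{Me}. Both parts follow from the smooth case of the main theorem of \cite{BDIKP}, applied to a moduli stack of objects of an abelian category. We write $\IC$ for the perverse intersection complex, normalized to have weight zero.

\begin{theorem}\label{integrality}
Let $\fX=\bigsqcup\fX_\alpha$ be the moduli stack of objects of a $\bC$-linear abelian category of finite length, graded by an additive class $\alpha$. Suppose that each non-empty $\fX_\alpha$ is a smooth connected quotient stack with a projective good moduli space $\rho:\fX_\alpha\to X_\alpha$. Suppose that $\dim\Hom-\dim\Ext^1$ depends only on the classes and is symmetric. Call $\alpha$ simple if it contains a simple object. Then:
\begin{enumerate}
\item $\displaystyle\sum_\alpha[\fX_\alpha]_\vir\,t^\alpha=\Exp\Bigl(\sum_{\alpha\text{ simple}}\frac{[\IH(X_\alpha)]_\vir\,t^\alpha}{y^{-1}-y}\Bigr)$.
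\item For simple $\alpha$, the complex $\IC_{X_\alpha}$ is a direct summand of $\rho_!\bQ[\dim\fX_\alpha-1]$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{chainsum}
We have $\ev(\Omega_{r,d})=\sum_m[\IH(P(r,d,m))]_\vir\,z^m$, where the sum is over those $m$ for which $(r,d,m)$ is simple.
\end{corollary}

\begin{proof}
Fix $d/r$. By Lemma \ref{ext}, on the categories of Lemma \ref{git}(2) we have
$$\dim\Hom(A'',A')-\dim\Ext^1(A'',A')=(1-g)r'r''+(m',m'').$$
This is symmetric, so Theorem \ref{integrality} applies for each value of $\theta/r$. By Proposition \ref{count}, Lemma \ref{git}(1), Lemma \ref{ext} and \eqref{dimadd},
$$1+\sum\ev(a_{r,d})\,t^r=\prod_{\sigma\in\bQ}\Bigl(1+\sum_{\theta/r=\sigma}[\fP^\theta(r,d,m)]_\vir\,z^mt^r\Bigr).$$
Apply Theorem \ref{integrality}(1) to each factor and compare with \eqref{Omega}.
\end{proof}

For coprime $r$ and $d$, Theorem \ref{integrality} is not needed. In this case $\fP^{ss}(r,d,m)$ is a $\mathbb G_m$-gerbe over the smooth projective variety $P(r,d,m)$, and the corollary is a restatement of Proposition \ref{count}.

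\section{Cohomology of the moduli spaces}\label{sec:moduli}

\begin{proposition}\label{decomp}
If $(r,d,m)$ is simple, then
$$\nu_*\IC_{P(r,d,m)}\simeq\bigoplus_\la\IC_{\oM_\la}\otimes V_\la(m).$$
Otherwise the right hand side is zero.
\end{proposition}

\begin{proof}
A chain over a stable sheaf is semistable and simple. If $M_\la$ is non-empty and $V_\la(m)\ne0$, there is such a chain of weight $m$ by Theorem \ref{local}. This proves the last assertion.

Let $(r,d,m)$ be simple. Over the stable locus, $\nu$ is a projective morphism from a smooth variety of dimension $D-(m,m)$, with fibres $Y_m(F)$. By Lemma \ref{dimM} and Theorem \ref{local}, for $F\in M_\la$ we have
$$\dim M_\la+2\dim Y_m(F)\le D-(m,m).$$
So this morphism is semismall, and the fibre over a point of $M_\la$ has $\dim V_\la(m)$ components of the maximal allowed dimension. The monodromy on these components is trivial, because the unit group of \eqref{group} is connected. The decomposition theorem for semismall maps \cite{BM}, in its version for Hodge modules \cite{Sa}, gives the required isomorphism over the stable locus.

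It remains to show that $\nu_*\IC$ is the intermediate extension of its restriction to that locus. Consider a point of $M_C(r,d)$ with stable factors $G_1,\dots,G_n$ of types $\la_1,\dots,\la_n$, where $n\ge2$. Let $\Phi$ be the fibre of $\fP^\theta(r,d,m)$ over this point.

A Jordan--H\"older filtration of $F(A)$ induces a filtration of $A$, whose quotients $A_j$ are chains of some weights $m_j$ over the $G_j$, taken in some order. Thus $\Phi$ is covered by the images of finitely many stacks of filtered chains, under representable morphisms. By Lemma \ref{ext} these stacks have dimensions
$$\sum_j(\dim Y_{m_j}(G_j)-1)+\sum_{j<l}\langle A_j,A_l\rangle.$$
All $A_j$ have the same slope. So \eqref{dimP}, \eqref{dimadd}, Theorem \ref{local} and Lemma \ref{dimM} give
\begin{align*}
2\dim\Phi&\le\dim\fP(r,d,m)-\sum_j\bigl((g-1)r_j^2-(\la_j,\la_j)+2\bigr)\\
&=\dim\fP(r,d,m)-n-\sum_j\dim M_{\la_j}.
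\end{align*}
The points whose factors have given ranks and types form a constructible set $Z$ of dimension at most $\sum_j\dim M_{\la_j}$. Hence
$$2\dim\Phi+\dim Z\le\dim\fP(r,d,m)-2.$$

By Theorem \ref{integrality}(2) and base change, the stalk of $\mathcal H^k(\nu_*\IC)$ at our point is a direct summand of $H_c^{k+\dim\fP-1}(\Phi)$. It can therefore be non-zero only if $\dim Z\le-k-1$. So $\nu_*\IC$ satisfies the strict support condition along the strictly semistable locus. It is self-dual, so it also satisfies the strict cosupport condition there. These two conditions characterize the intermediate extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take cohomology in Proposition \ref{decomp} and sum over $m$. By Corollary \ref{chainsum} and Lemma \ref{dimM},
\begin{equation}\label{star}
\ev\bigl((-y)^D\Omega_{r,d}\bigr)=\sum_\la\sum_k(-1)^k(-y)^{(\la,\la)}\,[\IH^k(\oM_\la)]\,\ch V_\la.
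\end{equation}
The group $\IH^k(\oM_\la)$ is pure of weight $k$, so there is no cancellation on the right.

First apply \eqref{star} to a rational curve with a single singular point of type $A_{2g}$. For this curve $G=\Sp(2g)$, and $\ev$ is the restriction to the maximal torus. It follows that the odd groups $\IH^k(\oM_\la)$ vanish and that
\begin{equation}\label{H}
(-y)^D\Omega_{r,d}=\sum_k(-y)^k\ch\bH^k
\end{equation}
for genuine finite-dimensional representations $\bH^k$ of $\Sp(2g)$. The element $-1$ acts on $\bH^k$ by $(-1)^k$. Next apply \eqref{star} to a smooth curve $X$. It shows that $\bH^*$ is the representation described in the introduction.

For an arbitrary $C$, substitute \eqref{H} into \eqref{star}, and compare the coefficients of $\ch V_\la$ in each weight. We get
$$[\IH^k(\oM_\la)]=y^k\ev\bigl(\ch\Hom_G(V_\la,\bH^{k+(\la,\la)})\bigr).$$
Polarizable pure Hodge structures are semisimple, so this proves the isomorphism and assertion (1).

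For (2) we need $\oM_0=M_C(r,d)$. Every $Y_0(F)$ is non-empty: take $U=\langle f\rangle$ in every summand at every step. Thus $M_C(r,d)$ is the image of the irreducible stack $\fP^{ss}(r,d,0)$. A smooth curve of genus $g\ge2$ has stable bundles of every rank and degree, so $\bH^0$ is the trivial representation. By (1) the open set $M_0$ is non-empty, and hence dense.
\end{proof}

For example, let $g=1$ and let $V$ be the standard representation. Then $\bH^*=\wedge^*V$ if $\gcd(r,d)=1$, and $\bH^*=0$ otherwise. So a nodal or cuspidal cubic has stable sheaves only in the coprime case. They then consist of a one-dimensional family of bundles and one further sheaf, which has type $\la=(1)$.

Now let $g=2$ and $(r,d)=(2,1)$. Then $\bH^*$ is the tensor product of $\wedge^*V$ with a module that is trivial of dimension one in degrees $0,2,4,6$ and equal to $V$ in degree $3$. On a rational curve with a point of type $A_3$ or $A_4$ there is no stable sheaf of type $(2,2)$. For the other types the intersection Betti numbers in even degrees are
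$$\begin{array}{c|ccccc}
\la&(0,0)&(1,0)&(1,1)&(2,0)&(2,1)\\\hline
\IH^{2*}(\oM_\la)&1,2,4,4,2,1&1,3,4,3,1&1,2,2,1&1,1&1
\end{array}$$

We turn to the classes of the strata themselves. For a sheaf $F$ of type $\la$ put
$$w_\la=\sum_m(-y)^{(m,m)}[Y_m(F)]\,z^m.$$
At a node, for instance,
$$w_b=\sum_{j,l=0}^b(-y)^{(j+l-b)^2}[\Gr(j,b)][\Gr(l,b)]\,z^{j+l-b}.$$

\begin{corollary}\label{strata}
If $\gcd(r,d)=1$, then
$$\sum_\la[M_\la]\,w_\la=\sum_k(-y)^k\ev(\ch\bH^k).$$
This identity determines all $[M_\la]$, and hence $[M_C(r,d)]$.
\end{corollary}

\begin{proof}
Torsors under the unit group of \eqref{group} are Zariski locally trivial. Hence $[P(r,d,m)]=\sum_\la[M_\la][Y_m(F_\la)]$, where $F_\la$ has type $\la$. Now use Corollary \ref{chainsum} and \eqref{H}.

By Theorem \ref{local}, the coefficient of $z^\la$ in $w_\la$ is the unit $(-y)^{(\la,\la)}$. Every other dominant monomial $z^m$ in $w_\la$ has $(m,m)<(\la,\la)$. So the system is triangular.
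\end{proof}

\begin{proof}[Proof of Theorem \ref{euler}]
Put $y=1$ in Corollary \ref{strata} and replace Hodge structures by their dimensions. We get
$$\sum_\la\eu(M_\la)\,\bar w_\la=\sum_k(-1)^k\ch\bH^k,\qquad
\bar w_\la=\sum_m\eu(Y_m(F))\,(-z)^m.$$
It is enough to show that $\bar w_\la(\gamma)=1$ for all $\la$. The function $\bar w_\la$ is a product over the singular points. The torus $(\bC^*)^r$ acts on $F_p=\bigoplus R_{i_a}$, and the fixed chains are the direct sums of chains of rank one. So we may consider a single point and $r=1$.

Let $\psi_s(j)=\sum_m\eu(Y_m(R_j))(-z)^m$, taken for chains with $s$ steps. Then $\psi_0$ is the indicator function of $j=0$. A step with $U=0$ or $U=W$ preserves the position and contributes $-z_s^{-1}$ or $-z_s$. The other steps form a projective line. If $j\ge1$, one of them leads to position $j-1$ and the others to $j+1$. If $j=0$, then $c$ of them lead to position $0$ and the others to position $1$, where $c$ is the number of branches. Hence $\psi_s=(J-z_s-z_s^{-1})\psi_{s-1}$, where
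$$(J\psi)(0)=c\,\psi(0)+(2-c)\psi(1),\qquad (J\psi)(j)=\psi(j-1)+\psi(j+1)\quad(j\ge1).$$

Define polynomials in $T$ by
$$h_0=1,\quad h_1=T-c,\quad h_2=Th_1-(2-c),\quad h_{j+1}=Th_j-h_{j-1}\ \ (j\ge2).$$
Then $h_j(J)\psi_0$ is the indicator function of $j$. For $T=u+u^{-1}$, induction on $\de$ gives
$$h_0+\dots+h_\de=\begin{cases}
u^\de+u^{\de-2}+\dots+u^{-\de}&\text{if }c=1,\\
u^\de-u^{\de-1}+\dots+u^{-\de}&\text{if }c=2.
\end{cases}$$
This equals $\prod_s(T-z_s-z_s^{-1})$ when the $z_s^{\pm1}$ are the eigenvalues of $\gamma_p$. At $\gamma_p$ we therefore have $\psi_\de=(h_0+\dots+h_\de)(J)\psi_0$, and this function equals $1$ at every $j\le\de$.
\end{proof}

For example, write $u^{-g}\det(u-\gamma)=h(u+u^{-1})$. In ranks one and two, \eqref{zagier} and Theorem \ref{euler} give
$$\eu(M_C(1,0))=h(2),\qquad \eu(M_C(2,1))=h(2)\,h'(2).$$
For a rational curve with $g$ nodes we have $h=(T-1)^g$, and these numbers are $1$ and $g$; compare \cite{Be} and \cite{Wu}.

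\end{document}
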